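\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Fm}{\mathfrak m}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\wt}{wt}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\title[Maximal singularities in every dimension]{Maximal singularities of Hilbert and Quot schemes of points in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

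\begin{document}

\begin{abstract}
Let $N\geq3$. For all sufficiently large $l$, tetrahedral or not, we show that a Borel-fixed point of $\Hilb^l(\BA^N)$ with the largest tangent space has the initial degree and the total Betti numbers of the lexsegment ideal considered by Brian\c{c}on and Iarrobino. This proves Rezaee's conjectural necessary condition in every dimension, apart from finitely many $l$. It also determines the maximal dimension of the tangent space, up to an error of smaller order than its square root. Along the way, we prove a sharp bound of Brian\c{c}on--Iarrobino type for Quot schemes of every rank and for all self-extension groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1978, Brian\c{c}on and Iarrobino asked how large a tangent space to $\Hilb^l(\BA^N)$ can be. Mackenzie and Rezaee answered this when $N=3$ and $l$ is tetrahedral. In this article, we treat arbitrary $N$ and non-tetrahedral $l$, and we extend the bound from ideals to modules.

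\subsection{History and relevant work}

There are two conjectures in \cite{BI}. The first says that for $l=\binom{k+N-1}{N}$ the largest tangent space occurs at the $k$-th power of the maximal ideal. The second says that for arbitrary $l$ it occurs at a lexsegment ideal $E(l)$. Sturmfels \cite{St} disproved the second conjecture, and Ramkumar and Sammartano \cite{RS} found infinitely many counterexamples. Rezaee \cite[Conjecture B]{Re} then conjectured that, for all $N\geq3$ and all $l$, a Borel-fixed ideal with the largest tangent space has the same initial degree as $E(l)$. This implies the first conjecture. A refinement is proposed in \cite{ARZ}.

The progress on these conjectures concerns $N=3$. The first conjecture was proved up to a factor $4/3$ in \cite{RS}. Mackenzie and Rezaee \cite{MR} settled it by showing that, at a Borel-fixed ideal of initial degree $m_1$, the tangent space has dimension at most
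\begin{equation}\label{eq:MR}
(2m_1+1)l-2\binom{m_1+2}{4}.
\end{equation}
Rezaee and Saberi \cite{RSa} sharpened this bound. They proved Conjecture B for $N=3$ and $l=\binom{k+2}{3}+j$ with $0\leq j\leq(k+3)/2$, and for a bounded number of further colengths for each $k$.

We use the description of tangent vectors by connected components from \cite{RS}. Counting them according to the sign of one coordinate is an idea of Haiman \cite{Ha}, also used in \cite{RS,MR,RSa}. We also rely on the extremal property of $E(l)$ found in \cite{ERV,Va}.

\subsection{Basic definitions}

Let $R=\BC[x_1,\dots,x_N]$ with $N\geq3$, and let $\Fm=(x_1,\dots,x_N)$. For an ideal $I$ of colength $l$, put $T(I)=\dim\Hom_R(I,R/I)$. We say that $I$ \emph{has the maximal singularity} if no ideal of colength $l$ has a larger value of $T$.

A monomial ideal $I$ is \emph{Borel-fixed} if $gx_i/x_j\in I$ whenever $g\in I$ is a monomial divisible by $x_j$ and $i<j$. Its initial degree $m_1$ is then the least exponent with $x_1^{m_1}\in I$. The monomials outside $I$ are called \emph{standard}.

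For $j\geq1$, let $h_j(e)$ be the number of monomials of degree $e$ in $j$ variables; it is zero for $e<0$. For $k\in\BN$, put $L_j(k)=\sum_{e<k}h_j(e)=\binom{k+j-1}{j}$. We extend $L_j$ to real arguments by linear interpolation, and by zero on the negative axis.

\begin{definition}[Lexsegment ideal]\label{def:E}
Let $E=E(l)$ be the ideal whose standard monomials are the $l$ smallest ones in the degree-lexicographic order with $x_1>\dots>x_N$. Define $k$ by $L_N(k)\leq l<L_N(k+1)$. Let $a$ be the least exponent of $x_1$ in a monomial of $E$ of degree $k$.
\end{definition}

For $R$-modules of finite length, write $\ext^p=\dim\Ext_R^p$ and
\[
\chi_i(M,M')=\sum_{p=0}^i(-1)^{i-p}\ext^p(M,M'),\qquad \chi_i(M)=\chi_i(M,M).
\]
Let $\Quot^l_r(\BA^N)$ be the scheme of quotients $M=R^r/K$ of length $l$. By the long exact sequence of $\Ext$, its tangent space $\Hom_R(K,M)$ has dimension $rl+\chi_1(M)$.

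\begin{definition}[Functions $\Psi_i$]
For $1\leq i,j\leq N-2$, put $c_{ij}=\binom{j-1}{i-1}+\binom{j-1}{N-2-i}$ and
\[
\omega_i(\kappa)=\sum_{j=1}^{N-2}c_{ij}L_j(\kappa),\qquad
\Psi_i(\kappa)=\sum_{t\in\BN}L_{N-1}(\kappa-t)\,\omega_i(\kappa-t).
\]
If $\kappa=k+\theta$ with $k\in\BN$, $0\leq\theta<1$ and $r\theta\in\BZ$, put
\[
F(r,\kappa)=(R/\Fm^k)^{r(1-\theta)}\oplus(R/\Fm^{k+1})^{r\theta}.
\]
\end{definition}

\subsection{Main results}

The following results are proved in Section \ref{sec:proofs}.

\begin{thm}[Upper bound]\label{thm:bound}
Let $M$ be an $R$-module of length $l$ generated by $r$ elements, and define the real number $\kappa\geq0$ by $l=rL_N(\kappa)$. Then
\[
\chi_i(M)\leq r^2\Psi_i(\kappa)\qquad(1\leq i\leq N-2).
\]
In particular, every tangent space to $\Quot^l_r(\BA^N)$ has dimension at most
\[
r^2L_{N-1}(\kappa)L_{N-1}(\kappa+1).
\]
Each of these bounds is attained if and only if $r\kappa\in\BZ$, and it is then attained at $F(r,\kappa)$.
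\end{thm}

For the Hilbert scheme and non-tetrahedral $l$, we obtain a much finer statement. Let $\mu(I)$ be the number of minimal generators of $I$, and $s(I)$ the dimension of the socle of $R/I$.

\begin{thm}[Large colengths]\label{thm:large}
For every $N\geq3$ there is $l_0(N)$ with the following property. If $I$ is a Borel-fixed ideal of colength $l\geq l_0(N)$ with the maximal singularity, then $m_1=k$, and $I$ has the same total Betti numbers as $E=E(l)$. Moreover,
\[
\max_{[J]\in\Hilb^l(\BA^N)}T(J)=\mu(E)s(E)+\binom{a+N-2}{N-1}+O\bigl(k^{N-1-1/N}\bigr),
\]
and the same estimate holds for $T(E)$.
\end{thm}

The leading term has order $k^{2N-2}$. So the second conjecture of \cite{BI} holds up to an error of smaller order than the square root of the maximum.

\begin{cor}[Brian\c{c}on--Iarrobino for modules and all $\Ext$ groups]\label{cor:ext}
If $M$ has length $r\binom{k+N-1}{N}$ and is generated by $r$ elements, then
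\[
\ext^p(M,M)\leq r^2\ext^p(R/\Fm^k,R/\Fm^k)\qquad\text{for all }p.
\]
The corresponding Quot scheme has its largest tangent space at $(R/\Fm^k)^r$.
\end{cor}

The case $r=p=1$ is the first conjecture of \cite{BI}.

\begin{cor}[Necessary condition]\label{cor:B}
For every $N\geq3$, \cite[Conjecture B]{Re} holds for all but finitely many $l$.
\end{cor}

\begin{cor}[Exact maxima]\label{cor:exact}
Let $k$ be large in terms of $N$, and let $0\leq a\leq k$. Then $E=x_1^a\Fm^{k-a}+\Fm^{k+1}$ is the only Borel-fixed ideal of its colength with the maximal singularity, and
\[
T(E)=\bigl(h_N(k+1)-h_{N-1}(k-a+1)\bigr)\bigl(h_N(k)-h_{N-1}(k-a)\bigr)+h_N(a-1).
\]
\end{cor}

\begin{remark}
We do not compute $l_0(N)$, and we do not prove Conjecture B for the non-tetrahedral $l<l_0(N)$. The statement on Betti numbers does need a threshold: Sturmfels' ideal $(x_1,x_2,x_3^2)^2$ has the maximal singularity for $N=3$ and $l=8$, but it has six generators, while $E(8)$ has seven. By the counterexamples in \cite{RS}, the error term cannot be omitted.
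\end{remark}

\subsection{Outline of the proofs}

We bound the change in $\chi_i(M)$ when $M$ is divided by its socle. For Borel-fixed modules, the terms which are quadratic in the socle dimension cancel, and iteration gives Theorem \ref{thm:bound}.

For Theorem \ref{thm:large}, we write $T(I)=\mu(I)s(I)+\nu(I)$. The first summand is largest at $E$. We estimate $\nu(I)$ by removing one variable at a time, and show that it cannot compensate for a loss in the first summand. One explicit family of ideals escapes this estimate, and we exclude it by direct computation.

\subsection*{Notation}
\begin{center}
\begin{tabular}{rl}
$R_j$, $I_j$:& The ring $\BC[x_1,\dots,x_j]$ and the ideal $I\cap R_j$.\\
$d_j(I)$:& The colength of $I_j$ in $R_j$; thus $d_1=m_1$ and $d_N=l$.\\
$\beta_p$:& The $p$-th total Betti number.\\
$w_y$:& The exponent of the variable $y$ in the monomial $w$.
\end{tabular}
\end{center}

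\subsection*{Conventions}
We put $\BN=\{0,1,2,\dots\}$. All ideals have finite colength. A Laurent monomial with a negative exponent belongs to no ideal. Constants in $O(\cdot)$ depend only on $N$, and $o(\cdot)$ refers to $k\to\infty$ with $N$ fixed.

\section{Background}

\subsection{Borel-fixed ideals}

Let $I$ be Borel-fixed. Then so is $I:\Fm=I:x_N$. The minimal generators of $I$ whose last variable is $x_{j+1}$ correspond to the standard monomials of $R_j$. Hence the Eliahou--Kervaire formula \cite{EK} reads
\begin{equation}\label{eq:EK}
\beta_0(R/I)=d_0,\qquad \beta_p(R/I)=\sum_{j=0}^{N-1}\binom{j}{p-1}d_j\quad(p\geq1).
\end{equation}
In particular, $\mu(I)=1+d_1+\dots+d_{N-1}$ and $s(I)=d_{N-1}$ for $I\neq R$.

Valla's theorem \cite{Va} (see also \cite{CS}) states that, in any number of variables, $E(l)$ has the largest total Betti numbers among homogeneous ideals of colength $l$. The contraction of $E(l)$ to $R_j$ is an ideal of the same kind, and its colength is non-decreasing in $l$. Applying the theorem to the last Betti number in $R_N,R_{N-1},\dots$, we get
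\begin{equation}\label{eq:Valla}
d_j(I)\leq d_j(E(l))\quad\text{for all $j$ and all Borel-fixed $I$ of colength at most $l$.}
\end{equation}

\begin{lemma}\label{lem:loss}
Let $1\leq t<n\leq N$ and $V\in\BN$. If $J\subseteq R_n$ is Borel-fixed of colength at most $d_n(E)-V$, then $d_t(J)\leq d_t(E)-\lfloor V/h_{n-t+1}(k)\rfloor$.
\end{lemma}

\begin{proof}
The monomials of $R_n$ with given degree and given exponents of $x_1,\dots,x_{t-1}$ form an interval of the order, and its last element lies in $R_t$. In degree at most $k$, such an interval has at most $h_{n-t+1}(k)$ elements. So at least $\lfloor V/h_{n-t+1}(k)\rfloor$ of the last $V$ standard monomials of $E_n$ lie in $R_t$. Now apply \eqref{eq:Valla} in $R_n$.
\end{proof}

The next lemma is a standard shadow estimate. Let $\rho_j(e)$ be the proportion of standard monomials of $I$ among the monomials of $R_j$ of degree $e$.

\begin{lemma}\label{lem:density}
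For $j\geq2$ we have $\rho_{j-1}(e)\leq\rho_j(e)$, with equality only if $\rho_j(e)\in\{0,1\}$.
\end{lemma}

\begin{proof}
Let $\sigma_t$ be the proportion of monomials $b\in R_{j-1}$ of degree $e-t$ for which $bx_j^t$ is standard. For $t<e$, choose $b$ uniformly, and divide it by a variable $x_i$ chosen with probability proportional to its exponent. The result is uniformly distributed. If $bx_j^t$ is standard, then so is $(b/x_i)x_j^{t+1}$. Thus $\rho_{j-1}(e)=\sigma_0\leq\dots\leq\sigma_e\in\{0,1\}$. Finally, $\rho_j(e)$ is an average of the $\sigma_t$ with positive weights.
\end{proof}

A \emph{Borel-fixed module} is a direct sum $M$ of $r$ modules $R/I$, where the ideals $I$ are Borel-fixed and may equal $R$. Let $d_j(M)$ be the sum of the $d_j(I)$, and let $\rho(e)$ be the average of $\rho_N(e)$ over the summands.

\begin{corollary}\label{cor:chord}
Let $M$ be Borel-fixed of length $rL_N(\kappa)$, let $k=\lfloor\kappa\rfloor$ and let $1\leq j<N$. Put $\xi=h_j(k)/h_N(k)$ and $c(e)=h_j(e)-\xi h_N(e)$. Then
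\[
L_j(\kappa)-d_j(M)/r\ \geq\ \sum_{e<k}(1-\rho(e))c(e)+\sum_{e>k}\rho(e)|c(e)|\ \geq\ 0.
\]
If $d_j(M)=rL_j(\kappa)$, then $r\kappa\in\BZ$ and $M\cong F(r,\kappa)$.
\end{corollary}

\begin{proof}
The ratio $h_j/h_N$ is strictly decreasing, so $c(e)$ has the sign of $k-e$. We have $L_j(\kappa)=\xi L_N(\kappa)+\sum_{e<k}c(e)$, while Lemma \ref{lem:density} gives
\[
d_j(M)/r\leq\sum_e\rho(e)h_j(e)=\xi L_N(\kappa)+\sum_e\rho(e)c(e).
\]
Subtracting gives the inequality. Equality forces $\rho(e)=1$ for $e<k$, $\rho(e)=0$ for $e>k$, and $\rho_N(k)\in\{0,1\}$ in each summand.
\end{proof}

\subsection{Filtration by socles}

Let $C(M,M')$ be the Koszul cochain complex of the operators $f\mapsto x_if-fx_i$ on $\Hom_\BC(M,M')$. It computes $\Ext_R^*(M,M')$ and is exact in each argument. We define $\chi_i$ for any complex in non-negative degrees by the same alternating sum of cohomology dimensions. For an exact sequence $0\to C'\to C\to C''\to0$ of such complexes,
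\begin{equation}\label{eq:sub}
\chi_i(C)=\chi_i(C')+\chi_i(C'')-\operatorname{rank}\bigl(H^i(C'')\to H^{i+1}(C')\bigr).
\end{equation}

\begin{lemma}\label{lem:filtration}
For a submodule $A\subseteq M$, the complex $C(M,M)\oplus C(A,A)$ has a filtration with quotients $C(M,A)$, $C(M/A,M/A)$ and $C(A,M)$.
\end{lemma}

\begin{proof}
Consider the maps
\[
C(M,A)\longrightarrow C(M,M)\oplus C(A,A)\longrightarrow C(A,M)
\]
given by $f\mapsto(f,f|_A)$ and $(f,g)\mapsto f|_A-g$. The first is injective and the second is surjective. The kernel of the second consists of the maps $f$ which preserve $A$. Its quotient by the image of the first is $C(M/A,M/A)$.
\end{proof}

\begin{corollary}\label{cor:peel}
Let $M$ be Borel-fixed, with socle $A$ of dimension $s$. For $1\leq i\leq N-2$,
\[
\chi_i(M)\leq\chi_i(M/A)+s\sum_{j=1}^{N-2}c_{ij}\,d_j(M).
\]
\end{corollary}

\begin{proof}
Write $\BC=R/\Fm$. Lemma \ref{lem:filtration} and \eqref{eq:sub} give
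\[
\chi_i(M)\leq\chi_i(M/A)+s\,\chi_i(M,\BC)+s\,\chi_i(\BC,M)-s^2\binom{N-1}{i}.
\]
We have $\ext^p(M,\BC)=\beta_p(M)$ and $\ext^p(\BC,M)=\beta_{N-p}(M)$, and the alternating sum of all Betti numbers is zero. So \eqref{eq:EK} yields
\[
\chi_i(M,\BC)=\sum_{j=1}^{N-1}\binom{j-1}{i-1}d_j,\qquad
\chi_i(\BC,M)=\chi_{N-1-i}(M,\BC)=\sum_{j=1}^{N-1}\binom{j-1}{N-2-i}d_j.
\]
Since $d_{N-1}=s$, the two terms with $j=N-1$ add up to $s\binom{N-1}{i}$. They cancel the last term above.
\end{proof}

\begin{remark}
For $N=3$ this says $T(I)\leq T(I:\Fm)+(2m_1+1)s(I)$. The initial degree of $I:\Fm$ is $m_1$ or $m_1-1$, and its colength is at least $\binom{m_1+1}{3}$. Hence \eqref{eq:MR} follows by induction.
\end{remark}

\subsection{Bounded components}

Let $I\neq R$ be Borel-fixed, fix $2\leq j\leq N$, and put $J=I_j$. Two Laurent monomials are adjacent if one is the other times a variable. By a \emph{component} of $J$ we mean a pair $(\alpha,U)$, where $\alpha\in\BZ^j$ and $U$ is a connected component of the set of monomials in $x^\alpha J\setminus J$ such that no element of $U$ has a negative exponent. By \cite[Proposition 1.5]{RS}, the components index a basis of $\Hom(J,R_j/J)$. The basis element $\varphi_U$ sends a monomial $g$ to $gx^\alpha$ if $gx^\alpha\in U$, and to zero otherwise.

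The components with $|U|=1$ correspond to pairs consisting of a minimal generator and a socle monomial. We call the other components \emph{large}, and write $\nu(I)$ for the number of large components of $I$. Thus
\begin{equation}\label{eq:T}
T(I)=\mu(I)s(I)+\nu(I).
\end{equation}

Put $y=x_{j-1}$ and $z=x_j$, and let $\pi\colon R_j\to R_{j-1}$ be the substitution $z\mapsto y$. It maps $J$ into $I_{j-1}$. In this subsection, the index $i$ runs over $1,\dots,j-2$.

\begin{definition}[Loose monomial]\label{def:loose}
A standard monomial $v\in R_j$ is \emph{loose} if $\pi(v)\in J$. Let $\Lambda$ be the set of loose monomials. For $q\in\BN$, define the following sets of monomials of $R_j$:
\begin{align*}
S_q&=\{w: w_y=q,\ wz\notin J,\ wz^2\in J,\ wx_i\in J\text{ for all }i\},\\
G_q&=\{g\in J: g_y=q,\ g/z\notin J,\ gz/x_i\notin J\text{ for all }i\},\\
G_\infty&=\{g\in J: g_z=0,\ g/y\notin J,\ gy/x_i\notin J\text{ for all }i\}.
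\end{align*}
\end{definition}

\begin{lemma}\label{lem:cases}
Every large component $(\alpha,U)$ of $J$ contains a monomial $w$ such that, with $g=w/x^\alpha$, one of the following holds.
\begin{enumerate}
\item[(a)] $\alpha_y<0$, $w\in S_q$ with $q<g_y$, and $gz/y\notin J$.
\item[(b)] $\alpha_y\geq0$, $g\in G_q$ with $q\leq w_y$, $wz\notin J$ and $wy\in J$.
\item[(c)] $\alpha_y\geq0$, $g\in G_\infty$, and $wz$ is loose.
\item[(d)] $\alpha_y\geq0$, $g_z=0$, and $\pi(wz)\notin J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^\circ=\{w\in U:wz\notin J\}$. The set $U$ contains $w$ and $wx$ for some $w$ and some variable $x$, so $U^\circ$ is non-empty by Borel-fixedness. For $w\in U^\circ$ and variables $x,x'$, we have two rules:
\begin{enumerate}
\item if $g/x\in J$, then $w/x\in U^\circ$;
\item if $wx\notin J$ and $gx/x'\in J$, then $wx/x'\in U^\circ$.
\end{enumerate}
The first is clear. For the second, $w,wx,wx/x'$ is a path in $U$, and $wxz/x'\notin J$ by Borel-fixedness.

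Suppose that $\alpha_y<0$. Choose $w\in U^\circ$ with $w_y$ minimal and, subject to this, with $w_z$ maximal. Then $wz^2\in J$. As $g_y>w_y$, we have $gx_i/y\in J$. Rule (2) now gives $wx_i\in J$ and $gz/y\notin J$. This is (a).

Suppose that $\alpha_y\geq0$. Let $U^*$ consist of the elements of $U^\circ$ of least total degree in $x_1,\dots,x_{j-2}$. By (2), $gz/x_i\notin J$ throughout $U^*$.

If $z$ divides $g$ throughout $U^*$, choose $w\in U^*$ with $w_y$ maximal and then with $w_z$ minimal. Since $gy/z\in J$, rule (2) gives $wy\in J$, and rule (1) gives $g/z\notin J$. This is (b).

Otherwise, choose $w\in U^*$ with $g_z=0$ and, subject to this, with $w_y$ minimal. If $wy\in J$, we have (b) again. If $wy\notin J$, the two rules give $g\in G_\infty$, so (c) or (d) holds.
\end{proof}

We give a large component of $I_j$ the weight $h_{N-j+1}(\alpha_z)$ if $j<N$, and the weight $1$ if $j=N$. Let $\nu_j$ be the total weight, so that $\nu_N=\nu(I)$. For a monomial $v\in R_j$ put $\wt(v)=h_{N-j+1}(v_z)$, and extend $\wt$ additively to sets. A component containing $w$ has weight at most $\wt(w)$.

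\begin{corollary}\label{cor:descent}
For $3\leq j\leq N$,
\[
\nu_j\leq\nu_{j-1}+|\Lambda|\max_{q\in\BN}\wt(S_q)+2\wt(\Lambda)\max_{q\in\BN\cup\{\infty\}}|G_q|.
\]
\end{corollary}

\begin{proof}
The pair $(g,w)$ determines the component. In case (a), $v=g(z/y)^{g_y-q}$ is loose and $v_y=q$. We recover $g$ as the first member of the sequence $v,vy/z,vy^2/z^2,\dots$ which lies in $J$. This gives the second term.

In case (b), $v=wz(z/y)^{w_y-q}$ is loose, $v_y=q$ and $\wt(v)\geq\wt(w)$. We recover $wz$ as the last standard member of the same sequence. In case (c), take $v=wz$. These two cases give the third term.

In case (d), restrict $\pi\circ\varphi_U$ to $I_{j-1}$. This is a homomorphism $I_{j-1}\to R_{j-1}/I_{j-1}$ of degree $\bar\alpha=(\alpha_1,\dots,\alpha_{j-2},\alpha_y+\alpha_z)$, and it is non-zero on $g$ and on $gy$. So $\pi(w)$ lies in a large component $(\bar\alpha,\bar U)$ of $I_{j-1}$, and $\varphi_U$ is non-zero on every monomial of $\bar U/x^{\bar\alpha}$. Therefore $\alpha$ and $\bar U$ determine $U$. Since $\alpha_y\geq0$ and $\alpha_z=w_z\geq0$, the components lying over $(\bar\alpha,\bar U)$ have total weight at most
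\[
\sum_{e=0}^{\bar\alpha_{j-1}}h_{N-j+1}(e)=h_{N-j+2}(\bar\alpha_{j-1}).
\]
This gives the first term.
\end{proof}

\subsection{Heights}

For $q<m_1$, let $\lambda_q$ be the least $e$ with $x_1^qx_2^e\in I$. These \emph{heights} form a set $H(I)=\{\lambda_0>\dots>\lambda_{m_1-1}\}$ of positive integers with sum $d_2(I)$. A \emph{gap} is a positive integer which is not a height. For example, $H(E)=\{1,\dots,k+1\}\setminus\{k+1-a\}$, so $d_2(E)=\binom{k+1}{2}+a$.

\begin{lemma}\label{lem:plane}
We have $\nu_2\leq\sum h_{N-1}(\lambda-\gamma-1)$, summed over the heights $\lambda$ and gaps $\gamma<\lambda$. Consequently,
\[
\text{\rm(i)}\ \ \nu_2\leq l-L_N(m_1),\qquad
\text{\rm(ii)}\ \ \nu_2\leq h_N\Bigl(d_2(I)-\tbinom{m_1+1}{2}-1\Bigr).
\]
\end{lemma}

\begin{proof}
A component of $I_2$ of non-zero weight has $\alpha_2\geq0$. Then $\alpha_1<0$, since otherwise $x^\alpha I_2\subseteq I_2$. So case (a) holds, with $w=x_1^qx_2^{\lambda_q-2}$ and $g=x_1^px_2^{\gamma-1}$, where $q<p$ and $\lambda_p<\gamma<\lambda_{p-1}$ (put $\lambda_{m_1}=0$). The height $\lambda_q$ and the gap $\gamma$ determine the component, and $\alpha_2=\lambda_q-\gamma-1$. This proves the first assertion.

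There are $\lambda_q-m_1+q$ gaps below $\lambda_q$. So the terms with $\lambda=\lambda_q$ add up to at most $\sum_{e=m_1-q}^{\lambda_q-1}h_{N-1}(e)$. This sum counts standard monomials of degree at least $m_1$ with $x_1$-exponent $q$, and (i) follows.

The number of pairs $(\lambda,\gamma)$ is $n=d_2(I)-\binom{m_1+1}{2}$. Given a pair, each integer $b$ with $\gamma<b<\lambda$ yields a pair $(\lambda,b)$ or $(b,\gamma)$ of smaller difference. If the pairs are listed by increasing difference, the $t$-th one therefore has difference at most $t$. So the sum is at most $\sum_{t=1}^nh_{N-1}(t-1)=h_N(n-1)$.
\end{proof}

For $N=3$, the first inequality of the next lemma appears in \cite{RSa}.

\begin{lemma}\label{lem:lex}
We have $\nu(E)\geq h_N(a-1)$. The inequality is strict if $a<k$ and
\begin{equation}\label{eq:special}
E=x_1^{a+1}\Fm^{k-a-1}+(x_1^ax_2^{k-a})+\Fm^{k+1}.
\end{equation}
\end{lemma}

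\begin{proof}
Let $f$ be a monomial of degree $a-1$. Send a monomial $g\in E$ to $gf/x_1^a$ if $x_1^a$ divides $g$, and to zero otherwise. This map $E\to R/E$ has degree $-1$. It is $R$-linear, because in the second case $\deg g\geq k+1$, and $R/E$ vanishes in degrees above $k$.

Put $g_0=x_1^ax_2^{k-a}\in E$. The image of $g_0x_N$ has degree $k$ and $x_1$-exponent less than $a$, so it is standard. Hence each $f$ gives a large component. Their degrees $\alpha$ are distinct and have $\alpha_1<0$. In the case \eqref{eq:special}, the homomorphism $\partial/\partial x_2$ is also non-zero on $g_0x_N$, and it has $\alpha_1=0$.
\end{proof}

For a finite set $H=\{\lambda_0>\lambda_1>\cdots\}$ of positive integers, let $I(H)$ be the Borel-fixed ideal whose standard monomials are the $x_1^qv$, where $v$ is a monomial in $x_2,\dots,x_N$ of degree less than $\lambda_q$. Its set of heights is $H$, and its colength is
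\[
\|H\|=\sum_{\lambda\in H}L_{N-1}(\lambda).
\]
Every Borel-fixed $I$ is contained in $I(H(I))$. The ideal $I(H)$ has no loose monomials for $j\geq3$, so it satisfies $\nu\leq\nu_2$ by Corollary \ref{cor:descent}.

\begin{lemma}\label{lem:minimal}
Let $0\leq b\leq k+1$. Among the sets $H$ with sum $\binom{k+1}{2}+b$, the value $\|H\|$ is minimal only at $\{1,\dots,k+1\}\setminus\{k+1-b\}$.
\end{lemma}

\begin{proof}
Suppose that $H$ has at least two gaps below its maximum, and let $\gamma<\gamma'$ be the first and the last. Replace $\gamma-1$ by $\gamma$ (insert $1$ if $\gamma=1$), and replace $\gamma'+1$ by $\gamma'$. The sum is unchanged, while $\|H\|$ changes by $h_{N-1}(\gamma-1)-h_{N-1}(\gamma')<0$. A set with at most one gap below its maximum is determined by its sum.
\end{proof}

\section{The proofs}\label{sec:proofs}

\subsection{The upper bound}

We first need a numerical lemma.

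\begin{lemma}\label{lem:numeric}
If $\kappa\geq0$ and $\kappa-1\leq\kappa'\leq\kappa$, then
\[
\Psi_i(\kappa')+\bigl(L_N(\kappa)-L_N(\kappa')\bigr)\omega_i(\kappa)\leq\Psi_i(\kappa).
\]
\end{lemma}

\begin{proof}
Write $f=L_{N-1}$ and $\omega=\omega_i$. Since $L_N(\kappa)-L_N(\kappa-1)=f(\kappa)$, equality holds for $\kappa'=\kappa-1$ and for $\kappa'=\kappa$. Between consecutive integers, each summand of $\Psi_i$ is a product of two non-decreasing affine functions, so the left side is convex in $\kappa'$ there. It remains to treat $\kappa'=k=\lfloor\kappa\rfloor$.

For $0\leq\theta\leq1$, put
\[
Q(\theta)=\Psi_i(k+\theta)-\Psi_i(k)-\theta f(k+1)\omega(k+\theta).
\]
This is a polynomial of degree at most two, and $Q(0)=Q(1)=0$. The coefficient of $\theta^2$ is
\[
\sum_{e=0}^k\bigl(f(e+1)-f(e)\bigr)\bigl(\omega(e+1)-\omega(e)\bigr)-f(k+1)\bigl(\omega(k+1)-\omega(k)\bigr).
\]
It is non-positive because $\omega$ is convex. Hence $Q\geq0$ on $[0,1]$.
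\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
For fixed length, $\chi_i(M)$ is a constant minus the rank of the $i$-th differential of $C(M,M)$. So it is upper semicontinuous. Passing to an initial submodule degenerates $M$ to a sum of $r$ quotients by monomial ideals. The orbit closure of this $r$-tuple of ideals under the triangular group is projective, so it contains a fixed point. We may thus assume that $M$ is Borel-fixed.

We argue by induction on $l$, the case $l=0$ being trivial. Let $A$ be the socle of $M$, and let $rL_N(\kappa')$ be the length of $M/A$, with $\kappa'\geq0$. By Corollary \ref{cor:chord}, $d_j(M)\leq rL_j(\kappa)$ for $1\leq j<N$. For $j=N-1$ this gives $\kappa'\geq\kappa-1$. By Corollary \ref{cor:peel}, induction and Lemma \ref{lem:numeric},
\[
\chi_i(M)\leq r^2\Psi_i(\kappa')+r^2\bigl(L_N(\kappa)-L_N(\kappa')\bigr)\omega_i(\kappa)\leq r^2\Psi_i(\kappa).
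\]
Since $c_{i,N-2}>0$, equality forces $d_{N-2}(M)=rL_{N-2}(\kappa)$, and hence $r\kappa\in\BZ$.

Conversely, let $M=F(r,\kappa)$, graded so that its whole socle $A$ has degree $0$. Then $M/A$ is $F(r,\kappa-1)$ or zero. Powers of $\Fm$ have linear resolutions, so for $1\leq p\leq N-1$ both $\Ext^p(M,A)$ and $\Ext^p(A,M)$ lie in internal degree $-p$. By Lemma \ref{lem:filtration} and induction, the same holds for $\Ext^p(M/A,M/A)$ and $\Ext^p(M,M)$. The connecting maps in \eqref{eq:sub} preserve the internal degree, so they vanish for $1\leq i\leq N-2$. Thus Corollary \ref{cor:peel} is an equality for $M$. As $d_j(M)=rL_j(\kappa)$, we get $\chi_i(M)=r^2\Psi_i(\kappa)$.

Finally, Pascal's rule gives $1+\omega_1(\kappa)=L_{N-1}(\kappa+1)-L_{N-1}(\kappa-1)$ for $\kappa\geq0$. Hence
\[
L_N(\kappa)+\Psi_1(\kappa)=\sum_{t\in\BN}L_{N-1}(\kappa-t)\bigl(1+\omega_1(\kappa-t)\bigr)=L_{N-1}(\kappa)L_{N-1}(\kappa+1),
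\]
which is the assertion on tangent spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ext}]
We have $\chi_0(M)\leq rl$, with equality for $(R/\Fm^k)^r$. By Theorem \ref{thm:bound}, this module also maximizes $\chi_1,\dots,\chi_{N-2}$. Since $\ext^p=\chi_p+\chi_{p-1}$, the claim follows for $p\leq N-2$. For $p=N-1$ and $p=N$, use the duality $\ext^p(M,M)=\ext^{N-p}(M,M)$.
\end{proof}

\subsection{The error term}

From now on, $I$ is a Borel-fixed ideal of colength $l\geq1$, and $E,k,a$ are as in Definition \ref{def:E}. Put
\[
\delta_j=d_j(E)-d_j(I),\qquad \delta=\delta_2+\dots+\delta_{N-1},\qquad
\varepsilon=\Bigl(\frac{k+1-m_1}{k}\Bigr)^{1/N}.
\]
By \eqref{eq:Valla}, all $\delta_j$ are non-negative. Also $\delta_1=k-m_1$ and $k^{-1/N}\leq\varepsilon\leq1$.

\begin{lemma}\label{lem:error}
We have $\nu(I)\leq\nu_2+O\bigl(\varepsilon k^{N-1}(\delta+1)\bigr)$.
\end{lemma}

\begin{proof}
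For every $n\geq1$, the number of standard monomials of $R_n$ of degree at least $m_1$ is
\begin{equation}\label{eq:shell}
d_n(I)-L_n(m_1)\leq L_n(k+1)-L_n(m_1)=O(\varepsilon^Nk^n).
\end{equation}
We fix $3\leq j\leq N$ and estimate the quantities in Corollary \ref{cor:descent}.

\smallskip
\emph{Claim 1.} Each of the sets $S_q$, $G_q$, $G_\infty$ has $O(\varepsilon k^{j-2})$ elements.

An element $v$ of such a set has the following properties.
\begin{enumerate}
\item Within the set, $v$ is determined by its factor $u$ in $x_1,\dots,x_{j-2}$.
\item Within the set, $v$ is determined by its degree and its exponents of $x_2,\dots,x_{j-2}$.
\item $\deg v\geq m_1-1$, and $v/x_i\notin I$ for all $i\leq j-2$.
\end{enumerate}
Properties (1) and (3) are immediate from Definition \ref{def:loose}. For (2), suppose that $v$ and $v'$ share these data, and that $v$ has the larger exponent of $x_1$. In the three cases $S_q$, $G_q$, $G_\infty$ respectively, Borel-fixedness gives
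\[
v'x_1\in I\Rightarrow vz\in I,\qquad v'\in I\Rightarrow vz/x_1\in I,\qquad v'\in I\Rightarrow vy/x_1\in I.
\]
Each is a contradiction.

Let $p$ be the least positive integer with $p^N/(N-1)!>l-L_N(m_1)$. By \eqref{eq:shell}, $p=O(\varepsilon k)$. Every standard monomial divisible by $x_1^p$ has degree less than $m_1+p$. Indeed, otherwise $p<m_1$ and $x_1^px_N^{m_1}$ is standard. Then so are all the monomials $bx_N^e$ of degree between $m_1$ and $m_1+p$ with $b\in R_{N-1}$ and $\deg b\leq p$. There are at least $p^N/(N-1)!$ of these, contrary to the choice of $p$.

By (3), an element $v$ with $x_1$-exponent greater than $p$ has degree between $m_1-1$ and $m_1+p$. By (2), there are $O(pk^{j-3})$ such elements.

We count the other elements by (1). By (3), the factor $u$ is standard or is a minimal generator of $I_{j-2}$. There are $O(pk^{j-3})$ choices of $u$ of degree less than $m_1$, and $O(\varepsilon^Nk^{j-2})$ standard choices of larger degree. The number of generators is $d_0+\dots+d_{j-3}=O(k^{j-3})$. This proves Claim 1.

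\smallskip
\emph{Claim 2.} We have $|\Lambda|=O(k(\delta+1))$, $\wt(\Lambda)=O(k^{N-j+1}(\delta+1))$ and $|\Lambda|=O(\varepsilon k^j)$.

For $n\in\{j,N\}$, let $J'\subseteq R_n$ be spanned by the monomials which fall into $I$ when $x_j,\dots,x_n$ are replaced by $x_{j-1}$. It is a Borel-fixed ideal containing $I_n$, and $d_{j-1}(J')=d_{j-1}(I)$. A monomial which becomes loose when $x_j,\dots,x_n$ are replaced by $x_j$ lies in $J'\setminus I_n$. The number of such monomials is $|\Lambda|$ for $n=j$, and $\wt(\Lambda)$ for $n=N$. By Lemma \ref{lem:loss}, it is less than $(\delta_{j-1}+1)h_{n-j+2}(k)$. This gives the first two bounds. The third follows from \eqref{eq:shell}, since loose monomials have degree at least $m_1$.

\smallskip
\emph{Claim 3.} If $j<N$, then $\wt(S_q)=O(\varepsilon k^{N-2})+O(\delta+1)$.

Let $D=2N(k+1)$, and let $V$ be the number of standard monomials of $R$ of degree at least $D$. By Lemma \ref{lem:density}, in each degree $e\geq D$ the fraction of them lying in $R_{N-1}$ is at most $(N-1)/(e+N-1)\leq1/(2k+2)$. Lemma \ref{lem:loss}, applied to $I+\Fm^D$, gives
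\[
\frac{V}{k+1}-1\leq\delta_{N-1}+\frac{V}{2k+2}.
\]
So $V=O(k(\delta+1))$.

By Claim 1, the elements $w\in S_q$ with $w_z\leq2D$ have total weight $O(\varepsilon k^{N-2})$. If $w_z>2D$, replace the factor $z^{w_z}$ of $w$ by any monomial in $x_j,\dots,x_N$ of degree between $w_z/2$ and $w_z$. The results are standard monomials of degree at least $D$, and their number is at least a constant multiple of $D\wt(w)$. By (1), different $w$ give disjoint sets. So these $w$ have total weight $O(V/D)=O(\delta+1)$. This proves Claim 3.

\smallskip
By Claims 1 and 2, the last term in Corollary \ref{cor:descent} is $O(\varepsilon k^{N-1}(\delta+1))$. So is the middle term when $j=N$, since then $\wt(S_q)=|S_q|$. When $j<N$, Claims 2 and 3 bound the middle term by
\[
O(k(\delta+1))\cdot O(\varepsilon k^{N-2})+O(\varepsilon k^{N-1})\cdot O(\delta+1).
\]
Summing over $j$ proves the lemma.
\end{proof}

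\begin{lemma}\label{lem:apriori}
If $I$ has the maximal singularity, then $\varepsilon=o(1)$.
\end{lemma}

\begin{proof}
Corollary \ref{cor:peel} gives $T(I)\leq T(I:\Fm)+s(I)W(I)$, where
\[
W(I)=1+d_1+\dots+d_{N-3}+2d_{N-2}=2d_{N-2}(I)+O(k^{N-3}).
\]
By the proof of Theorem \ref{thm:bound}, equality holds for powers of $\Fm$.

Fix $0<\eta<1$ and put $k'=\lfloor(1-\eta)k\rfloor$. Let $I'$ be the first ideal of colength at most $L_N(k')$ in the chain $I\subseteq I:\Fm\subseteq I:\Fm^2\subseteq\cdots$. Both $s$ and $W$ are non-increasing along the chain, and $s(I)=O(k^{N-1})$. Theorem \ref{thm:bound} gives $T(I')\leq T(\Fm^{k'})$. Also $T(I)\geq\mu(E)s(E)\geq T(\Fm^k)$. With $P=L_N(k)-L_N(k')$, we obtain
\[
2L_{N-2}(k')\,P\leq T(\Fm^k)-T(\Fm^{k'})\leq T(I)-T(I')\leq\bigl(P+O(k^{N-1})\bigr)W(I).
\]
Since $P$ has order $k^N$ and $\eta$ is arbitrary, $d_{N-2}(I)\geq(1-o(1))L_{N-2}(k)$. Corollary \ref{cor:chord} with $r=1$ and $j=N-2$ now gives
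\[
\sum_{e<k}(1-\rho(e))\,h_{N-2}(e)\Bigl(1-\frac{(e+N-1)(e+N-2)}{(k+N-1)(k+N-2)}\Bigr)=o(k^{N-2}).
\]
As $x_1^{m_1}\in I$, we have $1-\rho(e)\geq h_N(e-m_1)/h_N(e)$. Suppose that $m_1\leq(1-3\eta)k$ for a fixed $0<\eta<1/3$. Then the terms with $(1-2\eta)k\leq e\leq(1-\eta)k$ contribute at least a positive constant times $k^{N-2}$. This is impossible for large $k$, so $m_1/k\to1$.
\end{proof}

\subsection{The necessary condition}

The next lemma treats the ideals which the asymptotic estimates cannot separate from $E$. It holds for every $l$.

\begin{lemma}\label{lem:rigid}
If $\delta_2=0$ and $m_1<k$, then $T(I)<T(E)$.
\end{lemma}

\begin{proof}
Let $H=H(I)$. Then $\|H\|\leq l$, and $H$ has sum $d=\binom{k+1}{2}+a\geq\binom{m_1+2}{2}$. By \eqref{eq:Valla},
\begin{equation}\label{eq:next}
\|H'\|\geq l+1\quad\text{for every set $H'$ with sum $d+1$.}
\end{equation}

We first show that $1\notin H$. Suppose that $H$ contains $1,\dots,p$ but not $p+1$, where $p\geq1$. Its other elements can be lowered one unit at a time, remaining distinct, until they become $p+2,\dots,m_1+1$. This takes $d-\binom{m_1+2}{2}+p+1>p$ steps. Perform $p$ of these steps and insert $p+1$. The resulting set $H'$ has sum $d+1$, and
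\[
\|H'\|-\|H\|\leq\sum_{e=0}^ph_{N-1}(e)-p\,h_{N-1}(p+2)\leq0,
\]
because $h_{N-1}$ is strictly increasing on $\BN$ and $h_{N-1}(0)=1$. This contradicts \eqref{eq:next}.

Now apply \eqref{eq:next} to $H'=H\cup\{1\}$, for which $\|H'\|=\|H\|+1$. We get $\|H\|=l$, so $I=I(H)$. Moreover, $\|H'\|$ is minimal, so Lemma \ref{lem:minimal} gives $H'=\{1,\dots,k+1\}\setminus\{k-a\}$. This set contains $1$ and has $m_1+1\leq k$ elements, so $k-a\geq2$. The ideal $I(H')=x_1^{a+1}\Fm^{k-a-1}+\Fm^{k+1}$ has colength $l+1$, so $E$ is given by \eqref{eq:special}. Hence
\[
s(E)=h_N(k)-h_{N-1}(k-a-1)-1,\qquad \nu(E)\geq h_N(a-1)+1.
\]
The gaps of $H$ below its maximum are $1$ and $k-a$. By Lemma \ref{lem:plane},
\[
\nu(I)\leq\nu_2\leq h_N(k-1)-h_{N-1}(k-a-2)+h_N(a).
\]
Finally, $\mu(I)\leq\mu(E)-1$ and $s(I)\leq s(E)$. By \eqref{eq:T},
\[
T(E)-T(I)\geq s(E)+\nu(E)-\nu(I)\geq\sum_{e=a+1}^kh_{N-2}(e)-h_{N-2}(k-a-1).
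\]
The sum has at least two terms, one of which is $h_{N-2}(k)$. So the right side is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $I$ be Borel-fixed with the maximal singularity. Such an ideal exists by the degeneration in the proof of Theorem \ref{thm:bound}. Put $B=h_N(k-1)\leq s(E)$. Then
\[
\mu(E)s(E)-\mu(I)s(I)\geq(\delta_1+\delta)B.
\]
The ideal $E$ contains all monomials of degree $k$ divisible by $x_1^{a+1}$. So Lemma \ref{lem:plane}(i) gives
\[
\nu_2\leq\delta_1B+h_N(k)-h_N(k-a-1).
\]
We combine these inequalities with \eqref{eq:T} and Lemmas \ref{lem:lex}, \ref{lem:error} and \ref{lem:apriori}. The terms in $\delta_1$ cancel, and
\[
0\leq T(I)-T(E)\leq-\delta B+h_N(k)-h_N(k-a-1)-h_N(a-1)+o(B)(\delta+1).
\]
One of $k-a-1$ and $a-1$ is at least $k/2-1$. Dividing by $B$, we obtain
\[
\delta\leq1-2^{1-N}+o(1)(\delta+1).
\]
As $\delta\in\BN$, it vanishes for large $k$. Lemma \ref{lem:rigid} then gives $m_1=k$. Thus $d_j(I)=d_j(E)$ for all $j$, and the total Betti numbers agree by \eqref{eq:EK}.

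Now $\varepsilon=k^{-1/N}$, and Lemma \ref{lem:plane}(ii) gives $\nu_2\leq h_N(a-1)$. By Lemmas \ref{lem:lex} and \ref{lem:error},
\[
\mu(E)s(E)+h_N(a-1)\leq T(E)\leq T(I)\leq\mu(E)s(E)+h_N(a-1)+O(k^{N-1-1/N}).
\]
Since $h_N(a-1)=\binom{a+N-2}{N-1}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The conjecture asserts that $m_1=k$ for every Borel-fixed ideal with the maximal singularity. Theorem \ref{thm:large} gives this for $l\geq l_0(N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Here $E=E(l)=I(H)$ with $H=\{1,\dots,k+1\}\setminus\{k+1-a\}$. Let $I$ be Borel-fixed of colength $l$ with the maximal singularity. We have just shown that $d_2(I)=d_2(E)$, and we know that $\|H(I)\|\leq l=\|H\|$. By Lemma \ref{lem:minimal}, $H(I)=H$. So $I\subseteq E$, and therefore $I=E$.

Since $\nu(E)\leq\nu_2$, Lemmas \ref{lem:plane}(ii) and \ref{lem:lex} give $\nu(E)=h_N(a-1)$. The formula follows from \eqref{eq:T}, \eqref{eq:EK} and $d_j(E)=L_j(k+1)-h_j(k-a)$.
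\end{proof}

\begin{thebibliography}{99}

\bibitem{ARZ} A.~Ascott, F.~Rezaee and Z.~Zhou, \emph{A monotonicity conjecture for the local maximal singularity of the Hilbert scheme of points}, arXiv:2506.17704.

\bibitem{BI} J.~Brian\c{c}on and A.~Iarrobino, \emph{Dimension of the punctual Hilbert scheme}, J. Algebra \textbf{55} (1978), 536--544.

\bibitem{CS} G.~Caviglia and A.~Sammartano, \emph{Syzygies in Hilbert schemes of complete intersections}, arXiv:1903.08770.

\bibitem{EK} S.~Eliahou and M.~Kervaire, \emph{Minimal resolutions of some monomial ideals}, J. Algebra \textbf{129} (1990), 1--25.

\bibitem{ERV} J.~Elias, L.~Robbiano and G.~Valla, \emph{Number of generators of ideals}, Nagoya Math. J. \textbf{123} (1991), 39--76.

\bibitem{Ha} M.~Haiman, \emph{$t,q$-Catalan numbers and the Hilbert scheme}, Discrete Math. \textbf{193} (1998), 201--224.

\bibitem{MR} O.~Mackenzie and F.~Rezaee, \emph{A proof of the Brian\c{c}on-Iarrobino Conjecture in three dimensions}, arXiv:2508.21717.

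\bibitem{RS} R.~Ramkumar and A.~Sammartano, \emph{On the tangent space to the Hilbert scheme of points in $\mathbf P^3$}, Trans. Amer. Math. Soc. \textbf{375} (2022); arXiv:1910.07662.

\bibitem{Re} F.~Rezaee, \emph{Conjectural criteria for the most singular points of the Hilbert schemes of points}, arXiv:2312.04520.

\bibitem{RSa} F.~Rezaee and P.~Saberi, \emph{An obstruction to the maximal singularity of the Hilbert scheme of points on threefolds}, arXiv:2609.04054.

\bibitem{St} B.~Sturmfels, \emph{Four counterexamples in combinatorial algebraic geometry}, J. Algebra \textbf{230} (2000), 282--294.

\bibitem{Va} G.~Valla, \emph{On the Betti numbers of perfect ideals}, Compositio Math. \textbf{91} (1994), 305--319.

\end{thebibliography}

\end{document}
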